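\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\cC}{\mathscr{C}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
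\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Db}{D^b}

\title{Phantoms up to deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A phantom appears whenever a category with a full exceptional collection has a second exceptional collection of the same length which is not full. We prove that every such phantom is deformation equivalent to the zero category or to Krah's phantom on the blowup of the plane at ten points. The deformation class is determined by a sign in $\rK_2(\bZ)=\bZ/2$, computed from the Euler form. In particular, the phantoms of Kemboi et al.\ on rational surfaces are all deformation equivalent to Krah's, and the product of any two of them is deformation equivalent to zero.
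\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\bC$. Phantoms are nonzero smooth and proper categories whose Grothendieck group vanishes. They were first found on surfaces of general type and on their products \cite{BGKS,GO}. Kuznetsov conjectured that, once a category has a full exceptional collection of length $n$, all of its exceptional collections of length $n$ are full \cite[Conjecture 1.10]{KuzICM}. Krah \cite{Krah} disproved this on the blowup of $\bP^2$ at $10$ general points, where the orthogonal to his collection is a phantom $\cP_{\mathrm{Kr}}$.

Many further examples followed. Kemboi, Krashen, T.~Liu, Y.~Liu, Mackall, Makarova, Perry, Robotis, and Venkatesh \cite{Looming} constructed phantoms on blowups of $\bP^2$ at $11$ points (see also \cite{MXY1}) and of $\bF_2$ at $9$ points. They told these apart from each other and from $\cP_{\mathrm{Kr}}$ by the dimension of $\HH^2$, that is, by counting first order deformations. More phantoms on rational surfaces appear in \cite{MXY2,HLSZ}, and Liu and Shen \cite{LS} obtained infinitely many inequivalent phantoms from quivers with three vertices. Locally, the behavior of such categories in families is understood, since semiorthogonal decompositions deform uniquely with the ambient variety \cite{Hu,BOR}. Here we study the global question of how many deformation classes these phantoms form, and we show that there are at most two.

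A \emph{presentation} is a dg category $\cC$ together with a full exceptional collection $S_1,\dots,S_n$ and an exceptional collection $E_1,\dots,E_n$ of the same length. Its \emph{residual category} is
\[
\cP=\langle E_1,\dots,E_n\rangle^\perp\subset\cC .
\]
It satisfies $\rK_0(\cP)=0$, and if it is nonzero we call it a \emph{residual phantom}. Thus the residual phantoms are exactly those produced by counterexamples to Kuznetsov's conjecture. \emph{Deformation equivalence} is the equivalence relation generated by being two fibers of a smooth and proper family of categories over a connected curve. The curve may be reducible.

\begin{theorem}\label{thm:main}
Every residual phantom $\cP$ is deformation equivalent to $0$ or to $\cP_{\mathrm{Kr}}$. Moreover, $\cP\times\cP$ is deformation equivalent to $0$.
\end{theorem}

The alternative is governed by the Euler form. Join the bases $[S_i]$ and $[E_i]$ of $\rK_0(\cC)\otimes\bR$ by a path of bases, after changing the sign of one vector if necessary. The Gram matrices along the path begin and end in the contractible group of unitriangular matrices, so they define an element of $\pi_1(\GL^+(\bR))=\bZ/2$. We call it the \emph{sign} of the presentation. Theorem~\ref{thm:main} follows from a more precise statement, in which the deformation is realized on projective varieties.

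\begin{theorem}\label{thm:family}
Let $\cP_0$ and $\cP_1$ be the residual categories of two presentations with the same sign. Then there exist a connected affine curve $U$, a tower of projective bundles $\cX\to U$, and a $U$-linear semiorthogonal decomposition
\[
\Perf(\cX)=\langle\cP,F_1,\dots,F_r\rangle
\]
such that $F_1,\dots,F_r$ restricts to an exceptional collection of maximal length on every fiber, and such that $\cP_0$ and $\cP_1$ are equivalent to the fibers of $\cP$ at two points of $U$.
\end{theorem}

Krah's method applies an isometry $\iota$ of $\Pic(X)$ fixing $K_X$ to a full collection of line bundles on a rational surface $X$. The resulting sign is nontrivial precisely when $\iota$ exchanges the two components of the cone $\{D^2>0\}$ (Lemma~\ref{lem:surface}). This gives the following.

\begin{corollary}\label{cor:looming}
The three phantoms constructed in \cite{Looming}, on the blowups of $\bP^2$ at $10$ and $11$ points and of $\bF_2$ at $9$ points, are all deformation equivalent to $\cP_{\mathrm{Kr}}$.
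\end{corollary}

\begin{remark}
The locus where a semiorthogonal component vanishes is open. Theorem~\ref{thm:family}, applied to $\cP_{\mathrm{Kr}}\times\cP_{\mathrm{Kr}}$ and $0$, shows that it need not be closed. This is contrary to the conjecture on nontrivial decompositions in \cite[\S1.4]{BOR}.
\end{remark}

\begin{remark}\label{rem:limits}
The sign is an invariant of a presentation, and we do not prove that it depends only on the residual category. We therefore leave open whether the two classes in Theorem~\ref{thm:main} are distinct. See \S\ref{sec:questions}.
\end{remark}

\subsection{Outline of the construction}
Suppose we are given two presentations with the same sign.

\smallskip\noindent\emph{Step 1.}
Gluing on exceptional objects and mutating do not change the residual category. In \S\ref{sec:lattices} we use these operations to make the two presentations numerically identical. Adding one exceptional vector and removing another multiplies the Euler form by a transvection. These moves satisfy the Steinberg relations, so the only obstruction lies in $\rK_2(\bZ)$. The relations we check are modeled on van der Kallen's presentation of the Steinberg group \cite{vdK}.

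\smallskip\noindent\emph{Step 2.}
In \S\ref{sec:model} we describe both presentations by one graded path algebra and one list of graded modules, equipped with two different differentials. Scaling a differential to zero gives a degeneration, but in the limit the $E_i$ are no longer exceptional.

\smallskip\noindent\emph{Step 3.}
We repair the limit by gluing in an auxiliary algebra over which the $E_i$ have prescribed $\Ext$ groups. This algebra is built in \S\ref{sec:ext} by truncating a resolution, in the spirit of Wall's finiteness theorem \cite{Wall}, whose relevance to phantoms was discovered by Efimov \cite{Efimov}. The repaired limit depends on the differential only to first order, so the condition $d^2=0$ drops out. The two limits can then be joined by a line (\S\ref{sec:family}).

\subsection{Conventions}
Categories are idempotent complete pretriangulated dg categories, and fiber products and base changes are derived. Graded vector spaces are finite dimensional and obey the Koszul sign rule. For graded spaces or modules, $\Hom$ includes maps of all degrees. We put $[V]=\sum_m(\dim V^m)q^m$ and $\chi(V)=[V](-1)$. For a Laurent polynomial $f$ we write $\bar f(q)=f(q^{-1})$, and we compare Laurent polynomials coefficient by coefficient.

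\section{Preliminaries}

\subsection{Exceptional collections in families}\label{sec:rel}
Let $R$ be a finitely generated commutative $\bC$-algebra, and let $\cC$ be an $R$-linear category whose morphism complexes are perfect over $R$. Objects $E_1,\dots,E_n$ form an \emph{exceptional collection} if $\RHom(E_i,E_i)=R$ and $\RHom(E_i,E_j)=0$ for $i>j$. By Nakayama's lemma this can be tested on the fibers at closed points. Such a collection gives a semiorthogonal decomposition $\cC=\langle\cP,E_1,\dots,E_n\rangle$ which is compatible with base change, and it is \emph{full} if $\cP=0$. A category with a full exceptional collection is smooth and proper over $R$, and so are its semiorthogonal components.

For $G\in\cC$ one can glue an exceptional object $F$ to $\cC$, obtaining a category $\langle\cC,F\rangle$ in which $\RHom(-,F)|_{\cC}\simeq\RHom(-,G)$. This property determines the glued category \cite[\S4]{KL}.

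\subsection{Directed algebras}\label{sec:directed}
A \emph{directed algebra} is a finite dimensional dg algebra $\Lambda$ with closed orthogonal idempotents $e_1,\dots,e_n$ of sum $1$, such that $e_a\Lambda e_a=\bC$ and $e_b\Lambda e_a=0$ for $b<a$. For a left module $M$ we write $M(a)=e_aM$. The category $\Perf(\Lambda)$ consists of the finite dimensional dg modules, and the simple modules $S_1,\dots,S_n$ form a full exceptional collection. We call a module \emph{free} if it is a finite sum of shifts of the modules $\Lambda e_a$.

Every $\bC$-linear category with a full exceptional collection $S_1,\dots,S_n$ arises in this way, with $\Lambda=(\bC Q,d)$ the path algebra of a finite graded quiver equipped with a differential. Indeed, one takes the cobar construction of the $A_\infty$-algebra $\Ext^\bullet(\bigoplus S_a,\bigoplus S_a)$. We write $A_{ab}$ for the graded space of arrows $a\to b$, where $a<b$. For dg modules $M,M'$ over such an algebra, $\RHom(M,M')$ is the fiber of the commutator map
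\begin{equation}\label{eq:quiver}
C^0=\bigoplus_a\Hom(M(a),M'(a))\longrightarrow C^1=\bigoplus_{a<b}\Hom\bigl(A_{ab}\otimes M(a),M'(b)\bigr).
\end{equation}
Here $C^1$ is the complex of derivations $\Lambda\to\Hom(M,M')$ which vanish on the $e_a$.

Similarly, let $T$ be the tensor algebra of a semifree bimodule $N$ over a dg algebra $\Gamma$. For $T$-modules $M,M'$ there is a triangle
\begin{equation}\label{eq:tensor}
\RHom_T(M,M')\to\RHom_\Gamma(M,M')\to\RHom_{\Gamma\otimes\Gamma^{\mathrm{op}}}(N,\Hom(M,M')),
\end{equation}
whose second map is the commutator with the action of $N$.

\subsection{Lattices and the sign}
A \emph{lattice} is a free abelian group $L$ of finite rank with a bilinear form $\chi$ of determinant $1$. A sequence of vectors is \emph{exceptional} if its Gram matrix is upper unitriangular. A \emph{mutation} changes the sign of a vector, or replaces consecutive vectors $(x,y)$ by
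\[
(y-\chi(x,y)x,\ x)\qquad\text{or}\qquad(y,\ x-\chi(x,y)y).
\]
We write $P\sim P'$ if two exceptional sequences differ by mutations, and $PF$ for the concatenation of two sequences. The notation $\langle L_1,\dots,L_r\rangle$ indicates a direct sum in which $\chi(L_i,L_j)=0$ for $i>j$; an exceptional sequence stands for its span.

A \emph{pair} $(P,Q)$ consists of two exceptional bases of one lattice $L$. An \emph{extension} of $L$ is a lattice $\langle L,F\rangle$, together with the exceptional sequence $F$. The corresponding extension of the pair $(P,Q)$ is $(PF,QF)$.

Let $(P,Q)$ be a pair of rank $n\ge3$. Fix an orientation of $L\otimes\bR$, and make each basis positive by changing the sign of its first vector if necessary. Choose a path of real bases from $P$ to $Q$. Its Gram matrices define a class
\[
\mu(P,Q)\in\pi_1(\GL_n^+(\bR))=\bZ/2,
\]
the \emph{sign}. Changing the path by a loop $g$ adds $[g^t]+[g]=0$, and changing the orientation conjugates the loop by a constant matrix. So $\mu$ is well defined. In rank at most $2$ we first add orthogonal exceptional vectors.

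\begin{lemma}\label{lem:sign}
We have $\mu(P,Q)+\mu(Q,Q')=\mu(P,Q')$. The sign is invariant under mutations and extensions, and is additive on orthogonal sums.
\end{lemma}

\begin{proof}
For the first claim, concatenate paths. Suppose that $Q$ is a mutation of $P$. The base change matrix $g(G)$ is then a continuous function of the Gram matrix $G$ of $P$. It is defined for all real unitriangular $G$, and $g(G)^tGg(G)$ is always unitriangular. We may therefore deform $G$ to the identity. There $g$ is orthogonal and the loop can be taken constant, so $\mu(P,Q)=0$. In an extension, the off-diagonal block of the Gram matrices can be scaled to zero. Additivity follows from the other claims by changing one summand at a time.
\end{proof}

\begin{lemma}\label{lem:surface}
Let $X$ be a rational surface and let $\iota$ be an isometry of $\Pic(X)$ fixing $K_X$. Let $P$ be an exceptional basis of $\rK_0(X)$ consisting of classes of line bundles, and let $\iota P$ be obtained by applying $\iota$ to them. Then $\mu(P,\iota P)\neq0$ if and only if $\iota$ exchanges the two components of $\{D^2>0\}\subset\Pic(X)\otimes\bR$.
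\end{lemma}

\begin{proof}
In the Chern character coordinates $(r,c,s)$, Riemann--Roch reads
\[
\chi=rr'+rs'+r's-c.c'-\tfrac12K_X.(rc'-r'c).
\]
The isometry $g(r,c,s)=(r,\iota c,s)$ carries $P$ to $\iota P$. If $\det g=-1$, add an orthogonal exceptional vector on which $g$ acts by $-1$. The sign is then the class of the free loop $g_\lambda^t\chi g_\lambda$, where $g_\lambda$ is a path from $1$ to $g$.

Scaling the last term of $\chi$ to zero deforms it, through nondegenerate $g$-invariant forms, to a symmetric form. Within the orthogonal group of this form, deform $g$ to a matrix which is diagonal in an orthogonal basis. We can now take $g_\lambda$ to be a sum of rotations through $\pi$ in coordinate planes. A definite plane contributes a constant loop, and an indefinite plane contributes the generator. So the sign is nontrivial exactly when $g$ reverses the orientation of maximal negative subspaces. Since $g$ fixes $r$ and $s$, this happens exactly when $\iota$ exchanges the two cones.
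\end{proof}

\section{Exceptional bases up to stabilization}\label{sec:lattices}

Call two pairs \emph{stably equivalent} if they have extensions which are isometric up to mutations of the two bases. Two extensions $\langle L,F\rangle$ and $\langle L,F'\rangle$ have a common extension $\langle L,F,F'\rangle$ in which $F$ and $F'$ are orthogonal to each other. We call it their \emph{amalgam}. It follows that stable equivalence is transitive.

\begin{proposition}\label{prop:lattice}
Two pairs with the same sign are stably equivalent.
\end{proposition}

\subsection{The group of pairs}
Let $\cG$ be the commutative monoid of stable equivalence classes $[P,Q]$ under orthogonal sum. Its zero is $[P,P]$.

\begin{lemma}\label{lem:cocycle}
We have $[P,Q]+[Q,Q']=[P,Q']$. In particular, $\cG$ is a group.
\end{lemma}

\begin{proof}
Take two copies $L_1,L_2$ of $L$, and form $\langle L_1,L_2\rangle$ with $\chi(x_1,y_2)=\chi(x,y)$. The vectors $x_3=x_2-x_1$ form a third copy of $L$. Mutating the right block through the left block three times gives
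\[
P_1Q_2\sim Q_3P_1\sim P_2Q_3\sim(-Q_1)P_2\sim Q_1P_2 .
\]
Now glue one copy of $L$ in this way to each of two mutually orthogonal copies. Bases of the three copies can be permuted arbitrarily by mutations. Hence the bases $P\oplus Q$ and $Q\oplus P$ of $L\oplus L$ become mutation equivalent in an extension, and
\[
[P,Q]+[Q,Q']=[P\oplus Q,Q\oplus Q']=[Q\oplus P,Q\oplus Q']=[P,Q'].\qedhere
\]
\end{proof}

We also need lattices which may have no exceptional basis. A \emph{structure} on $L$ is an extension $M=\langle L,F\rangle$ together with an exceptional basis $P$ of $M$. For structures $\sigma=(F,P)$ and $\sigma'=(F',P')$, put
\[
\delta(\sigma,\sigma')=[PF',P'F]\in\cG,
\]
computed in the amalgam. Lemma~\ref{lem:cocycle}, applied in a triple amalgam, gives
\[
\delta(\sigma,\sigma')+\delta(\sigma',\sigma'')=\delta(\sigma,\sigma''),\qquad\text{and so}\qquad\delta(\sigma,\sigma)=0 .
\]
The value of $\delta$ does not change if we mutate $F$ or $P$, or enlarge $(F,P)$ to $(FF'',PF'')$ by extending $M$. If $\sigma$ and $\sigma'$ have the same underlying extension, then $\delta(\sigma,\sigma')=[P,P']+\delta(\sigma',\sigma')=[P,P']$. Thus $\delta$ may be computed in any common extension.

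Let $T(L)$ be the set of structures on $L$ modulo the relation $\delta=0$. If $N$ is an extension of $L$, a structure on $N$ is also one on $L$. The resulting \emph{restriction map} $T(N)\to T(L)$ preserves $\delta$, and it is surjective by amalgamation. It is therefore a bijection.

We regard $N=\langle F_-,L,F_+\rangle$ as an extension of $L$ by mutating $F_-$ past $L$, that is, by projecting it along $L$ to $\{x:\chi(x,L)=0\}$. The restriction map does not change under mutations of $F_-$ or $F_+$. Restriction maps are transitive in towers, since mutating past $\langle L,F\rangle$ is the same as mutating past $L$ and then past $F$.

\subsection{Moves}
Fix $L=\bZ^n$ with $n\geq3$. We let the form vary, and write $T(\chi)$ for $T(L,\chi)$. The group $\SL_n(\bZ)$ acts freely and transitively on the forms of determinant $1$ by $\chi^\tau(x,y)=\chi(\tau x,y)$. This is a right action, so in this section we compose bijections from left to right.

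Let $v\in L$ and $\psi\in L^\vee$ satisfy $\psi(v)=0$, and put $\tau x=x-\psi(x)v$. Define $N=\langle L,f\rangle$ by $\chi(x,f)=\psi(x)-\chi(x,v)$ for $x\in L$. Then $g=f+v$ is exceptional, and $\chi(x,g)=\psi(x)$ on $L$. Hence
\[
N=\langle g,L'\rangle,\qquad L'=\{x-\psi(x)g:x\in L\}.
\]
Projection along $g$ identifies $(L,\chi^\tau)$ with $L'$. The two restriction maps give a $\delta$-preserving bijection
\[
\Phi(v,\psi)\colon T(\chi)\xleftarrow{\ \sim\ }T(N)\xrightarrow{\ \sim\ }T(\chi^\tau),
\]
which we call a \emph{move}. Conversely, in any extension $\langle L,f\rangle$, an exceptional vector $g\in f+L$ defines a move, with $v=g-f$ and $\psi=\chi(-,g)$.

\begin{lemma}\label{lem:moves}
Let $\tau_1$ be the transvection attached to $(v_1,\psi_1)$. Then:
\begin{enumerate}
\item $\Phi(0,\psi)=\id$;
\item $\Phi(v,\psi_1)\Phi(v,\psi_2)=\Phi(v,\psi_1+\psi_2)$;
\item $\Phi(v_1,\psi_1)\Phi(v_2,\psi_2)=\Phi(\tau_1v_2,\psi_2\tau_1^{-1})\Phi(v_1,\psi_1)$.
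\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $g=f$. Given a structure $(F,P)$ on $L$, with lattice $M$, form the amalgam $\langle M,f\rangle=\langle f,M'\rangle$. Mutation through $f$ is an isometry $M\to M'$ which fixes $F$ and extends the identification $L\to L'$. It takes $P$ to a basis $P'$ with $Pf\sim fP'$. So the move takes $(F,P)$ to the isometric structure $(F,P')$.

Two successive moves can be performed inside one lattice
\[
\langle L,f_1,f_2\rangle=\langle g_1,L',f_2\rangle=\langle g_1,g_2,L''\rangle .
\]
The functional $\chi(-,f_2)$ is prescribed only on $L'$, so we may choose $c=\chi(f_1,f_2)$ freely. The composite of the moves is given by restriction from this lattice to $L$ and to $L''$, these two being identified by projection along $\langle g_1,g_2\rangle$. It therefore does not change if we mutate $(f_1,f_2)$ and $(g_1,g_2)$. Put $\alpha=\psi_1(v_2)$ and $\beta=\psi_2(v_1)$. Then $g_1=f_1+v_1$ and $g_2=f_2+v_2-\alpha g_1$, and
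\[
\chi(g_1,g_2)=c-\alpha+\beta,\qquad\chi(x,g_2)=\psi_2(x)+\chi(g_1,g_2)\psi_1(x)\quad\text{for }x\in L .
\]

(2) Here $\alpha=\beta=0$. Take $c=1$, and mutate to $(f_2,f_1-f_2)$ and $(g_2,g_1-g_2)$. The first move is now $\Phi(v,\psi_1+\psi_2)$. The second is trivial by (1), because $g_1-g_2=f_1-f_2$.

(3) Take $c=\alpha$, and mutate to $(f_2-\alpha f_1,f_1)$ and $(g_2,g_1-\beta g_2)$. The first move now has vector $v_2-\alpha v_1=\tau_1v_2$ and covector $\psi=\psi_2+\beta\psi_1=\psi_2\tau_1^{-1}$. The second has vector $v_1-\beta g_2=v_1-\psi(v_1)g_2$, which is identified with $v_1$. Its covector is $x\mapsto\chi(x-\psi(x)g_2,\,g_1-\beta g_2)=\psi_1(x)$.
\end{proof}

The Steinberg group $\St_n(\bZ)$ has generators $x_{ij}(a)$ for $i\ne j$ and $a\in\bZ$. They are additive in $a$, and for $i\neq l$ the commutator $[x_{ij}(a),x_{kl}(b)]$ equals $x_{il}(ab)$ if $j=k$ and $1$ otherwise. Let $b_1,\dots,b_n$ be the standard basis of $L$. By Lemma~\ref{lem:moves}, the assignment
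\[
x_{ij}(a)\mapsto\Phi(b_i,-ab_j^\vee)
\]
respects these relations. Indeed, by (3), conjugation by $x_{kl}(b)$ with $l\neq i$ fixes $b_i$ and changes only the covector, and then (2) applies. So $\St_n(\bZ)$ acts on $\bigsqcup_\chi T(\chi)$, covering the action of $\SL_n(\bZ)$ on forms. When $\chi$ is unitriangular, let $\sigma_\chi\in T(\chi)$ be the structure given by the standard basis.

\begin{lemma}\label{lem:orbit}
\begin{enumerate}
\item The structures $\sigma_\chi$ lie in a single orbit of $\St_n(\bZ)$.
\item For $h\in\SL_n(\bZ)$, transport of structures along the isometry $h\colon(L,\chi(h-,h-))\to(L,\chi)$ preserves each orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The moves with $v=b_j$ and $\psi=ab_i^\vee$, for $i<j$, connect all unitriangular forms. For such a move, $\chi(b_l,f)=0$ when $l>j$, and $\chi(b_j,f)=-1$. Mutating $f$ to the front of $(b_1,\dots,b_n,f)$ therefore gives $g$, followed by the vectors $b_l-\psi(b_l)g$. So the move takes $\sigma_\chi$ to $\sigma_{\chi^\tau}$.

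(2) We may assume that $h=\tau$ is an elementary matrix with entry $\pm1$. Consider the corresponding move $\langle L,f\rangle=\langle g,L'\rangle$, and mutate $g$ past $L'$ to get $\langle L',g'\rangle$. Since $v\in L'$, we have $f\in g'+L'$. Hence $f$ defines a second move $\Phi(u,\varphi)$, from $\langle L',g'\rangle$ to $\langle f,L''\rangle$. Modulo $f$ we have $x-\psi(x)g\equiv\tau x$. By Lemma~\ref{lem:moves}(1), the composite of the two moves is therefore inverse to transport along $\tau$.

It remains to see that $\Phi(u,\varphi)$ comes from $\St_n(\bZ)$. Its transvection is $\tau^{-1}\tau^\dagger\tau$, where $\chi(\tau^\dagger x,y)=\chi(x,\tau y)$. This is conjugate in $\GL_n(\bZ)$ to the transpose of $\tau$, so $u$ and $\varphi$ are primitive. As $n\geq3$, the pair $(u,\varphi)$ lies in the $\SL_n(\bZ)$-orbit of $(b_1,b_2^\vee)$. By Lemma~\ref{lem:moves}(3), $\Phi(u,\varphi)$ is then conjugate under $\St_n(\bZ)$ to $\Phi(b_1,b_2^\vee)$.
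\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
For $n\geq3$, the kernel of $\St_n(\bZ)\to\SL_n(\bZ)$ has order $2$ \cite[Theorem 10.1]{Milnor}. Let $z$ be its generator, which is central. Given a pair $(P,Q)$ of rank $n$, use $P$ as the standard basis, and change a sign so that $Q=hP$ with $h\in\SL_n(\bZ)$. By Lemma~\ref{lem:orbit}, the structure $Q\in T(\chi)$ lies in the orbit of $\sigma_\chi$. The stabilizer of the form $\chi$ is $\{1,z\}$, so $[P,Q]$ is $0$ or $\delta(\sigma_\chi,\sigma_\chi z)$. The latter element does not depend on $\chi$, by Lemma~\ref{lem:orbit}(1) and the centrality of $z$.

Any finitely many elements of $\cG$ are represented in a common rank, so $\cG$ has at most two elements. The homomorphism $\mu\colon\cG\to\bZ/2$ is surjective, by Lemma~\ref{lem:surface} applied to Krah's involution $D\mapsto-D-2(D.K_X)K_X$ on the blowup of $\bP^2$ at $10$ points. Hence $\mu$ is an isomorphism.
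\end{proof}

\section{Prescribing Ext groups}\label{sec:ext}

\subsection{Complexes with prescribed values}
Call three graded spaces \emph{balanced} if their polynomials $u,v,w$ satisfy
\[
v\ne0,\qquad\tfrac45v\le u\le\tfrac65v,\qquad\tfrac45v\le w\le\tfrac65v .
\]
Tensoring all three with one nonzero graded space preserves this property.

\begin{lemma}\label{lem:three}
Let $u,v,w$ be as above, and let $H$ be a graded space with $[H]=(1+q)c$, where $-v\le5c\le v$. Let $U,V,W$ be graded spaces with
\[
[U]=2(1+q)u,\qquad[V]=(1+q)^2v,\qquad[W]=2q(1+q)w .
\]
Then $U\oplus V\oplus W$ has a differential whose only components are $U\to V$, $U\to W$, and $V\to W$, and whose cohomology is isomorphic to $H$ and injects into the quotient complex $U$.
\end{lemma}

\begin{proof}
The polynomials
\begin{align*}
m_{UV}&=(v+2u-2w-c)+qv,\\
m_{UW}&=(2w-v)+q(2u-v-c),\\
m_{VW}&=v+q(v+2w-2u+c)
\end{align*}
have nonnegative coefficients, and they satisfy
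\[
[U]=[H]+m_{UV}+m_{UW},\qquad[V]=qm_{UV}+m_{VW},\qquad[W]=qm_{UW}+qm_{VW}.
\]
Decompose $U,V,W$ accordingly. Let the differential map each summand $m$ isomorphically onto the matching summand $qm$, and let it vanish on the other summands.
\end{proof}

Let $\Delta$ be a finite dimensional graded algebra with a set of orthogonal idempotents of sum $1$, and let $(Z_\alpha)$ be a finite family of graded modules. We regard $\Delta$ as a dg algebra with zero differential. Assume that there are three idempotents $e_1,e_2,e_3$ in the set with the following properties.
\begin{enumerate}
\item[(a)] For $1\le a<b\le3$ there are graded subspaces $J_{ab}\subset e_b\Delta e_a$ mapping isomorphically onto $\prod_\alpha\Hom(Z_\alpha(a),Z_\alpha(b))$, and $J_{23}J_{12}\subset J_{13}$.
\item[(b)] Each $Z_\alpha$ is generated by $Z_\alpha(1)$, and has no nonzero vector killed by $e_3\Delta$.
\item[(c)] For each $\alpha$, the spaces $Z_\alpha(1),Z_\alpha(2),Z_\alpha(3)$ are balanced.
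\end{enumerate}

\begin{proposition}\label{prop:values}
Let $F$ be a free $\Delta$-module, and let $H_\alpha\subset\Hom_\Delta(F,Z_\alpha)$ be graded subspaces with $\chi(H_\alpha)=0$. Then there is a morphism $F\to N$ to a finite semifree dg module such that, for every $\alpha$, the cohomology of $\RHom_\Delta(N,Z_\alpha)$ maps isomorphically onto $H_\alpha$.
\end{proposition}

\begin{proof}
Write $[H_\alpha]=(1+q)c_\alpha$. After tensoring with one sufficiently large graded space, the spaces in (c) satisfy the hypothesis of Lemma~\ref{lem:three} for every $\alpha$. So there are free modules $F_1,F_2,F_3$, with $F_a$ a sum of shifts of $\Delta e_a$, such that the lemma applies to
\[
U_\alpha=\Hom(F_1,Z_\alpha),\qquad V_\alpha=\Hom(F_2,Z_\alpha),\qquad W_\alpha=\Hom(F_3,Z_\alpha),
\]
both with $H=H_\alpha$ and with $H=0$. By (a), any choice of differentials as in the lemma, one for each $\alpha$, is induced by a differential on $N_0=F_1\oplus F_2\oplus F_3$. Its square has entries in $J_{13}$ and acts trivially on every $Z_\alpha$, so it vanishes. The dg module $N_0$ is semifree, and $F_1$ is a dg submodule.

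Let $\cT$ be the Verdier quotient of $\Perf(\Delta)$ by the objects killed by all the functors $\RHom(-,Z_\alpha)$. We claim that, for free modules $F',F''$, every family of linear maps $\Hom(F'',Z_\alpha)\to\Hom(F',Z_\alpha)$ of a fixed degree is induced by a morphism in $\cT$. Call such families \emph{realizable}. They are closed under sums and composition, and by (a) they include all families $U_\alpha\to W_\alpha$.

First take $H=0$. Then $N_0=0$ in $\cT$, so $N_0/F_1\to F_1[1]$ is invertible there. Its inverse, followed by the projection $N_0/F_1\to F_3$, gives a realizable family $\beta_\alpha\colon W_\alpha\to U_\alpha$. Up to sign, $\beta_\alpha(x)$ is the $U_\alpha$-component of any element with differential $x$. Thus $\beta_\alpha$ maps the summand $qm_{UW}$ isomorphically onto $m_{UW}$, and kills $qm_{VW}$.

Since $m_{UW}\ge\frac35(1+q)v$, the summands $m_{UW}$ and $qm_{UW}$ are nonzero in every degree in which $U_\alpha$ and $W_\alpha$, respectively, are nonzero. Fix $\alpha$, a homogeneous vector $x\in U_\alpha$, and a homogeneous functional $\lambda$ on $W_\alpha$. We may choose the decompositions so that $x\in\operatorname{im}\beta_\alpha$ and $\lambda$ vanishes on $\ker\beta_\alpha$. The family equal to $x\otimes\lambda$ at $\alpha$ and to zero elsewhere is then of the form $\beta\phi\beta$, for a family $\phi\colon U\to W$ supported at $\alpha$. It follows that all families $Z_\alpha(3)\to Z_\alpha(1)$ are realizable. By (b), composing these on both sides with elements of $\Delta$ and taking sums gives all families. This proves the claim.

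Now construct $N_0$ with $H=H_\alpha$. The inclusion $F_1\to N_0$ embeds the cohomology of $\RHom(N_0,Z_\alpha)$ in $U_\alpha$. By the claim, some morphism $F\to F_1$ in $\cT$ carries these subspaces isomorphically onto the given $H_\alpha$. Write the composite $F\to N_0$ as a fraction $F\to N\leftarrow N_0$, where $N_0\to N$ is invertible in $\cT$. The morphism $F\to N$ is the one required.
\end{proof}

\subsection{Making a sequence exceptional}\label{sec:exc}
Let $\Lambda$ be a graded path algebra, with zero differential, on $n\geq6$ vertices. Let $E_1,\dots,E_n$ be graded $\Lambda$-modules satisfying the following conditions.
\begin{enumerate}
\item[(P1)] The action map $A_{ab}\to\prod_i\Hom(E_i(a),E_i(b))$ is surjective for all $a<b$.
\item[(P2)] There is a Laurent polynomial $p\neq0$ with $p\le[E_i(a)]\le\frac{21}{20}p$ for all $i$ and $a$.
\item[(P3)] We have $\chi(E_i,E_j)=\delta_{ij}$ for $i\geq j$, where $\chi$ is the Euler form of $\Perf(\Lambda)$.
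\end{enumerate}
Split the vertices into $I_1=\{1,2,3\}$ and $I_2=\{4,\dots,n\}$. An arrow is \emph{crossing} if it goes from $I_1$ to $I_2$, and \emph{inner} otherwise. For the modules $E_i,E_j$, the space $C^1$ of \eqref{eq:quiver} splits accordingly as $C^{\mathrm{in}}_{ij}\oplus C^{\mathrm{cr}}_{ij}$. By (P1), the kernel of \eqref{eq:quiver} is $\bC\cdot\id$ if $i=j$, and zero otherwise. Let $V_{ij}$ be its cokernel. Then
\[
\RHom_\Lambda(E_i,E_j)\simeq\bC^{\delta_{ij}}\oplus V_{ij}[-1].
\]

\begin{proposition}\label{prop:ext}
For $i\geq j$, let $H_{ij}\subset C^{\mathrm{cr}}_{ij}$ be graded subspaces with $\chi(H_{ij})=0$. There is a directed algebra $\Gamma$ on the same vertices, a homomorphism $\Lambda\to\Gamma$ fixing the idempotents, and an extension of each $E_i$ to a $\Gamma$-module, such that
\[
\RHom_\Gamma(E_i,E_j)\simeq\bC^{\delta_{ij}}\oplus(C^{\mathrm{in}}_{ij}\oplus H_{ij})[-1]\qquad\text{for }i\geq j .
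\]
Restriction to $\Lambda$ induces the natural map $C^{\mathrm{in}}_{ij}\oplus H_{ij}\to V_{ij}$.
\end{proposition}

\begin{proof}
Let $X_i$ and $Y_i$ be the parts of $E_i$ supported on $I_1$ and $I_2$.

\smallskip\noindent\emph{The two halves.}
Start with the directed graded algebra on $\{1,2,3\}$ whose space of maps $a\to b$, for $a<b$, is $\prod_i\Hom(X_i(a),X_i(b))$. Freely adjoin the inner arrows of $\Lambda$ in $I_1$, with their given action on the $X_i$. Then freely adjoin arrows of even or odd degree, acting by zero, until the Euler pairings of the simple modules agree with those over $\Lambda$. Call the result $\Gamma_1$. Construct $\Gamma_2$ on $I_2$ in the same way, starting from the three vertices $4,5,n$ and leaving the other vertices isolated at first.

A directed graded algebra on three vertices has global dimension at most $2$, and adjoining free arrows preserves this bound. So $\Gamma_1$ and $\Gamma_2$ have global dimension at most $2$. By (P1), both $\Hom_{\Gamma_1}(X_i,X_j)$ and $\Hom_{\Gamma_2}(Y_i,Y_j)$ equal $\bC^{\delta_{ij}}$.

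Put $\Delta=\Gamma_2\otimes\Gamma_1^{\mathrm{op}}$ and $Z_{ij}=\Hom(X_i,Y_j)$. The idempotents of $\Delta$ are indexed by $I_1\times I_2$. For the family $(Z_{ij})$ and the three idempotents $(3,4)$, $(2,5)$, $(1,n)$, condition (a) holds by construction, (b) holds by (P1), and (c) holds by (P2). So Proposition~\ref{prop:values} applies. Let $F^{\mathrm{cr}}$ be the free $\Delta$-module on the crossing arrows, so that $\Hom_\Delta(F^{\mathrm{cr}},Z_{ij})=C^{\mathrm{cr}}_{ij}$.

\smallskip\noindent\emph{The gluing bimodule.}
Let $B_0=\bigoplus_lZ_{ll}$, and choose a resolution $F_\bullet\to B_0$ by free graded $\Delta$-modules. The complex $K^\bullet_{ij}=\Hom_\Delta(F_\bullet,Z_{ij})$ of graded spaces computes the graded $\Ext$ groups
\[
\Ext^m_\Delta(B_0,Z_{ij})=\bigoplus_l\bigoplus_{m'+m''=m}\Ext^{m'}_{\Gamma_1}(X_i,X_l)\otimes\Ext^{m''}_{\Gamma_2}(Y_l,Y_j).
\]
Each $E_i$ carries an action of $B_0$, through the projection $B_0\to Z_{ii}$. Taking commutators with these actions gives maps
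\begin{equation}\label{eq:petri}
\Pi^m_{ij}=\Ext^m_{\Gamma_1}(X_i,X_j)\oplus\Ext^m_{\Gamma_2}(Y_i,Y_j)\longrightarrow\Ext^m_\Delta(B_0,Z_{ij}),
\end{equation}
which send $(f,g)$ to $f\otimes\id_{Y_j}-\id_{X_i}\otimes g$. This map is surjective with kernel $\bC^{\delta_{ij}}$ for $m=0$, bijective for $m=1$, and injective for $m=2$. Its source vanishes for $m>2$. We will truncate $F_\bullet$ so as to remove the cokernel.

Let $L_{ij}\subset K^2_{ij}$ be the space of cocycles whose class lies in the image of $\Pi^2_{ij}$. For $i\geq j$,
\[
\chi(K^0_{ij})-\chi(K^1_{ij})+\chi(L_{ij})=\chi(X_i,X_j)+\chi(Y_i,Y_j)-\delta_{ij}=\chi(C^{\mathrm{cr}}_{ij}).
\]
The second equality uses (P3) and our normalization of the Euler forms of $\Gamma_1$ and $\Gamma_2$. Adding a contractible complex of free modules in positions $3$ and $2$, we may assume that $F_2$ has the class of $F^{\mathrm{cr}}-F_0+F_1$ in $\rK_0(\Perf(\Delta))$. Odd shifts supply the negative multiples. Then $\chi(K^2_{ij})=\chi(L_{ij})$ for $i\geq j$.

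Choose graded complements $L'_{ij}$ to $L_{ij}$ in $K^2_{ij}$ for $i\geq j$, and put $L'_{ij}=0$ for $i<j$. These have Euler characteristic zero, so Proposition~\ref{prop:values} gives a morphism $F_2\to N'$ which realizes them. Let $B$ be the total dg module of
\[
F_2\longrightarrow F_1\oplus N'\longrightarrow F_0,
\]
where the map $N'\to F_0$ is zero. It is finite and semifree, and it maps to $B_0$. For $i\geq j$, the induced map $\RHom(B_0,Z_{ij})\to\RHom(B,Z_{ij})$ is the totalization of the projection of $K^\bullet_{ij}$ onto
\[
K^0_{ij}\longrightarrow K^1_{ij}\longrightarrow K^2_{ij}/L'_{ij}\cong L_{ij}.
\]
Hence, on cohomology, its composite with \eqref{eq:petri} is surjective with kernel $\bC^{\delta_{ij}}$.

Let $\Gamma'=\Gamma_1\oplus\Gamma_2\oplus B$ be the tensor algebra of $B$ over $\Gamma_1\times\Gamma_2$. It is directed, and it acts on each $E_i$. By \eqref{eq:tensor}, the $E_i$ form an exceptional collection over $\Gamma'$. Every arrow $x$ of $\Lambda$ acts on all the $E_i$ as some closed element $x'\in\Gamma'$ with the same degree and endpoints. For inner arrows this holds by construction, and for crossing arrows it holds because $F_0\to B_0$ is surjective.

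\smallskip\noindent\emph{Restoring the required classes.}
Proposition~\ref{prop:values} gives a morphism $\nu\colon F^{\mathrm{cr}}\to N^{\mathrm{cr}}$ which realizes the $H_{ij}$, where $H_{ij}=0$ for $i<j$. Since $\Gamma'$ is triangular, $N^{\mathrm{cr}}$ is also semifree as a $\Gamma'$-bimodule. Let $N^{\mathrm{in}}$ be the free $\Gamma'$-bimodule with one generator $\nu(x)$ for each inner arrow $x$. Let $\Gamma$ be the tensor algebra of $N=N^{\mathrm{in}}\oplus N^{\mathrm{cr}}$ over $\Gamma'$. It is again directed. Let $N$ act on the $E_i$ by zero, and define $\Lambda\to\Gamma$ by $x\mapsto x'+\nu(x)$.

The second map in \eqref{eq:tensor} now vanishes, which gives the stated formula for $\RHom_\Gamma(E_i,E_j)$. A cocycle $\phi\colon N\to\Hom(E_i,E_j)$ corresponds to the derivation of $\Gamma$ which vanishes on $\Gamma'$ and equals $\phi$ on $N$. Its restriction to $\Lambda$ is $x\mapsto\phi(\nu(x))$. This proves the last assertion.
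\end{proof}

\section{Deformations of phantoms}

Two presentations are \emph{numerically identical} if they have the same length, the same numbers $\chi(S_a,S_b)$, and the same coordinates of the classes $[E_i]$ in the basis $[S_a]$.

\begin{theorem}\label{thm:hprinciple}
Given two numerically identical presentations of length $n\geq6$, there is a connected affine curve $U$ and a $U$-linear category, with a full exceptional collection and a second exceptional collection of length $n$, which has both presentations among its fibers.
\end{theorem}

\subsection{A common model}\label{sec:model}

\begin{lemma}\label{lem:model}
There are a graded path algebra $\Lambda$ and graded modules $E_1,\dots,E_n$ satisfying \emph{(P1)--(P3)}, and two systems of differentials $d_0,d_1$ on $\Lambda$ and the $E_i$, which give the two presentations. Moreover, for $i\geq j$ there are graded subspaces $H_{ij}\subset C^{\mathrm{cr}}_{ij}$ with $\chi(H_{ij})=0$ such that $W_{ij}=C^{\mathrm{in}}_{ij}\oplus H_{ij}$ injects into $V_{ij}$, and such that both induced maps
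\[
d_0,\,d_1\colon W_{ij}\longrightarrow V_{ij}/W_{ij}
\]
are bijective.
\end{lemma}

\begin{proof}
Describe each presentation by a dg path algebra and finite dimensional dg modules, as in \S\ref{sec:directed}. The numbers $\chi(A_{ab})$ and $\chi(E_i(a))$ are the same for both. The following two operations do not change a presentation.
\begin{itemize}
\item Add to $E_i$ a two dimensional contractible module supported at a vertex $a$.
\item Adjoin arrows $g,g'\colon a\to b$ with $dg=g'$, where $g$ acts on the $E_i$ by arbitrary maps and $g'$ acts by their differentials.
\end{itemize}
They add $q^m(1+q)$, for any chosen $m$, to $[E_i(a)]$ or to $[A_{ab}]$. Using them we can make two polynomials with the same value at $-1$ equal, and we can prescribe the derivative at $-1$. We proceed in the following order.

(i) Make the polynomials $[E_i(a)]$ the same in both models, with vanishing derivative at $-1$. Then add $p=r(q+2+q^{-1})^m$ to all of them, with $r\gg m\gg0$. This keeps the derivatives and gives (P2).

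(ii) Adjoin pairs of arrows until (P1) holds. Then make the polynomials $f_{ab}=[A_{ab}]$ of inner arrows the same in both models, with $(\bar f_{ab})'(-1)=f_{ab}(-1)$.

(iii) For each composable pair consisting of an inner arrow $x$ and one of the crossing arrows $y$ present so far, adjoin crossing arrows $g,g'$ which act by zero, with $dg=g'$. Give $g'$ the endpoints and degree of the composite path, say $yx$, and replace the generator $g'$ by $g''=g'-yx$. Thus $dg=g''+yx$. Do the same for paths $xy$.

(iv) Make the polynomials $f_{ab}$ of crossing arrows the same in both models, with $(\bar f_{ab})'(-1)=0$.

Identify the graded spaces $E_i(a)$ of the two models. The two maps in (P1) are surjections from isomorphic graded spaces, so we can identify the spaces $A_{ab}$ compatibly with them. The two models now differ only in their differentials. Condition (P3) holds because Euler forms do not depend on differentials.

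Fix $i\geq j$ and drop the indices. Both $d_0$ and $d_1$ induce differentials on $V$. They are acyclic, because the $E_i$ form an exceptional collection in each presentation. So their kernels $Z_0,Z_1\subset V$ have the same polynomial $q[V]/(1+q)$.

We claim that $C^{\mathrm{in}}$ injects into $V/Z_k$ for $k=0,1$. Let $\phi\in C^{\mathrm{in}}$ be a derivation whose differential is an inner derivation. That differential vanishes on the arrows $g$ of (iii), since they act by zero. As $\phi$ vanishes on $g$, $g''$, and $y$, we obtain $y\,\phi(x)=0$, or $\phi(x)\,y=0$, for all $y$. By (P1) this forces $\phi(x)=0$, proving the claim.

The images of $Z_0$ and $Z_1$ in $V/C^{\mathrm{in}}$ have equal dimension in each degree, so they have a common graded complement. Lift it to a graded subspace $H\subset C^{\mathrm{cr}}$. Then $W=C^{\mathrm{in}}\oplus H$ is a complement to both $Z_0$ and $Z_1$, so both maps $W\to V/W$ are bijective. Finally, we have
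\[
(1+q)[W]=[V]=\delta_{ij}-\sum_a\overline{[E_i(a)]}\,[E_j(a)]+\sum_{a<b}\bar f_{ab}\,\overline{[E_i(a)]}\,[E_j(b)].
\]
Differentiating at $q=-1$ and using (i), (ii), and (iv) gives $\chi(W)=\chi(C^{\mathrm{in}})$. Hence $\chi(H)=0$.
\end{proof}

\subsection{The family}\label{sec:family}

\begin{proof}[Proof of Theorem~\ref{thm:hprinciple}]
Take the data of Lemma~\ref{lem:model}, and let $\Lambda\to\Gamma$ be given by Proposition~\ref{prop:ext}. Put
\[
R=\bC[s,t]/\bigl(t\,s(1-s)\bigr),\qquad D=(1-s)d_0+sd_1 .
\]
The curve $\Spec R$ is the union of the lines $s=0$ and $s=1$ with the line $t=0$ joining them. The operator $D$ acts on $\Lambda\otimes R$ and on each $E_i\otimes R$, and it satisfies the Leibniz rule. Since $D^2$ is divisible by $s(1-s)$, we have $tD^2=0$. So we obtain a dg algebra $\Lambda_R=(\Lambda\otimes R,tD)$, with dg modules $E_{i,R}=(E_i\otimes R,tD)$.

Let $K=R[\epsilon]$ be the Koszul algebra of $t$, with $\deg\epsilon=-1$, $\epsilon^2=0$, and $\partial\epsilon=t$. The operator $\theta=1+\epsilon D$ is an automorphism of the graded algebra $\Lambda\otimes K$, and it acts compatibly on $E_i\otimes K$. Since $tD^2=0$,
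\[
\partial\theta=\partial+tD+\epsilon D\partial=\theta(\partial+tD).
\]
Thus $\theta$ identifies $\Lambda_R\otimes_RK$ with $\Lambda\otimes K$, and $E_{i,R}\otimes_RK$ with $E_i\otimes K$. We may therefore form the $R$-linear category
\[
\cC=\Perf(\Lambda_R)\times_{\Perf(\Lambda\otimes K)}\Perf(\Gamma\otimes K).
\]
Here the first functor is base change to $K$ followed by transport along $\theta$, and the second is restriction along $\Lambda\to\Gamma$. Morphism complexes in $\cC$ are fiber products of those in the three categories, so they are perfect over $R$.

Each of the three categories has a semiorthogonal decomposition whose $a$th component consists of the modules supported at the vertex $a$. Both functors preserve the components, and hence commute with the projections onto them. So $\cC$ has a semiorthogonal decomposition with $n$ components, each equivalent to
\[
\Perf(R)\times_{\Perf(K)}\Perf(K)\simeq\Perf(R).
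\]
In other words, $\cC$ has a full exceptional collection $\widetilde S_1,\dots,\widetilde S_n$ lying over the simple modules. It also contains the objects $\widetilde E_i=(E_{i,R},E_i\otimes K,\theta)$. We examine these at the closed points of $\Spec R$.

At a point with $t\neq0$, the fiber of $K$ is acyclic and $s\in\{0,1\}$. The fiber of $\cC$ is therefore $\Perf(\Lambda,td_s)$, and $\widetilde E_i$ becomes $(E_i,td_s)$. Multiplying the elements of degree $m$ by $t^m$ identifies these data with the given presentation numbered $s$.

At a point with $t=0$, the fiber of $K$ is $\bC[\epsilon]$ with zero differential. The complex $\RHom(\widetilde E_i,\widetilde E_j)$ specializes to the fiber of the difference map
\[
\RHom_\Lambda(E_i,E_j)\oplus\bigl(\RHom_\Gamma(E_i,E_j)\otimes\bC[\epsilon]\bigr)\longrightarrow\RHom_\Lambda(E_i,E_j)\otimes\bC[\epsilon],
\]
whose first component is transport along $1+\epsilon D$. Let $i\geq j$. On multiples of the identity, which occur when $i=j$, this map is surjective with kernel $\bC$. By Proposition~\ref{prop:ext}, on the rest of the cohomology it is given, up to signs, by
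\[
V_{ij}\oplus W_{ij}\oplus\epsilon W_{ij}\longrightarrow V_{ij}\oplus\epsilon V_{ij},\qquad(v,w,\epsilon w')\longmapsto(v-w)+\epsilon(Dv-w').
\]
This is bijective exactly when $D\colon W_{ij}\to V_{ij}/W_{ij}$ is bijective. That is an open condition on $s$, and by Lemma~\ref{lem:model} it holds at $s=0$ and $s=1$.

Let $U$ be obtained from $\Spec R$ by removing the finitely many points of the line $t=0$ at which one of these conditions fails. The curve $U$ is affine, and it is connected because it contains both nodes. The objects $\widetilde E_i$ form an exceptional collection on every closed fiber over $U$, and hence over $U$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
By Proposition~\ref{prop:lattice}, the pairs of bases attached to the two presentations are stably equivalent. Each step of a stable equivalence lifts to presentations without changing the residual category. Mutations and sign changes lift to mutations and shifts. For an extension by a vector $f$, the functional $\chi(-,f)$ on $\rK_0(\cC)$ equals $\chi(-,G)$ for some $G\in\cC$, by unimodularity. Gluing an exceptional object $F$ along $G$ gives
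\[
\langle\cC,F\rangle=\langle S_1,\dots,S_n,F\rangle=\langle\cP,E_1,\dots,E_n,F\rangle .
\]
We may thus assume that the presentations are numerically identical and of length at least $6$. Theorem~\ref{thm:hprinciple} gives a $U$-linear category $\langle\cP,\widetilde E_1,\dots,\widetilde E_n\rangle$ with a full exceptional collection of length $n$, such that $\cP_0$ and $\cP_1$ are fibers of $\cP$. By Lemma~\ref{lem:embed}, this category is generated by part of a full exceptional collection on a tower of projective bundles $\cX\to U$. Mutate the remaining members of that collection to its right, and append them to the $\widetilde E_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:looming}]
The zero category has a presentation with trivial sign. The involutions used for Krah's phantom, and for the phantoms of \cite{Looming} on $\mathrm{Bl}_{11}\bP^2$ and $\mathrm{Bl}_9\bF_2$, act by $-1$ on $K_X^\perp$. Since $K_X^2<0$, this subspace contains a class of positive square. The third involution of \cite{Looming} acts by $-1$ on a plane with intersection matrix $\left(\begin{smallmatrix}-4&3\\3&-2\end{smallmatrix}\right)$, which also contains such a class. By Lemma~\ref{lem:surface}, all four presentations have nontrivial sign. Finally, the product of any presentation with itself has trivial sign, by Lemma~\ref{lem:sign}. All the assertions now follow from Theorem~\ref{thm:family}.
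\end{proof}

\subsection{Questions}\label{sec:questions}
The sign is constant in a connected family of presentations. Our results therefore say that presentations fall into exactly two classes up to gluing, mutation, and deformation. For the phantoms themselves, one point remains.

\begin{question}
Is $\cP_{\mathrm{Kr}}$ deformation equivalent to $0$?
\end{question}

By Theorem~\ref{thm:family}, the answer is yes if some category has two \emph{full} exceptional collections whose classes form a pair with nontrivial sign. By Lemma~\ref{lem:sign}, two such collections would remain inequivalent under mutation after any number of exceptional objects are glued on.

Efimov \cite{Efimov} embeds every universal phantom in a category with a full exceptional collection. We do not know whether the complement can be chosen to be generated by an exceptional collection, which our method requires.

\begin{question}
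Is every universal phantom deformation equivalent to a residual one? Is this so for the phantoms on Barlow surfaces constructed in \cite{BGKS}?
\end{question}

\appendix

\section{Geometric realization over a base}

Over a field, the following lemma is due to Orlov \cite[Theorem 5.8]{Orlov}. We give a proof over a base.

\begin{lemma}\label{lem:embed}
Let $U$ be a connected affine scheme of finite type over $\bC$, and let $\cC$ be a $U$-linear category with a full exceptional collection $C_1,\dots,C_n$. There is a tower of projective bundles $\cX\to U$ with a full exceptional collection of line bundles, containing $\cO_\cX$, such that some subcollection generates a category $U$-linearly equivalent to $\cC$.
\end{lemma}

\begin{proof}
For $n=1$ take $\cX=U$. Suppose that $\cC'=\langle C_1,\dots,C_{n-1}\rangle$ has been realized on $\cX'$. The functor $\RHom(-,C_n)$ on $\cC'$ is represented by an object $G\in\cC'$. After shifting $C_n$, we may take $G$ to be a complex of vector bundles on $\cX'$ in degrees $0,\dots,m$, with $m\geq1$.

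Let $p\colon\cX'\times\bP^m\to\cX'$ be the projection. Let $T^\bullet\to\cO_{\bP^m}$ be the Koszul resolution, in which $T^{-b}$ is a sum of copies of $\cO(-b-1)$. Let $V$ be the quotient of the total complex $G\boxtimes T$ by its terms of positive degree. These terms involve only $\cO(-1),\dots,\cO(-m)$, so $Rp_*V\simeq G$. The complex $V$ consists of vector bundles in degrees at most $0$, and its fiber at each point has no cohomology in negative degrees, since the same is true of $G$. So $V$ is quasi-isomorphic to a vector bundle. Adding $\cO(-1)^{\oplus2}$, we may assume that it has rank at least $2$.

Let $\pi\colon\cX\to\cX'\times\bP^m$ be the projective bundle with $R\pi_*\cO_\pi(1)=V$. For $F\in\cC'$ we have
\[
\RHom(\pi^*p^*F,\cO_\pi(1))\simeq\RHom(F,G),\qquad\RHom(\cO_\pi(1),\pi^*p^*F)=0 .
\]
Hence $\langle\pi^*p^*\cC',\cO_\pi(1)\rangle\simeq\cC$, by \S\ref{sec:rel}. The projective bundle formula, applied twice, gives a full exceptional collection of line bundles on $\cX$ which contains the pullback of the collection on $\cX'$ and, after it, $\cO_\pi(1)$.
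\end{proof}

\begin{thebibliography}{BGKS15}

\bibitem[BOR20]{BOR} P.~Belmans, S.~Okawa, and A.~T.~Ricolfi, \emph{Moduli spaces of semiorthogonal decompositions in families}, arXiv:2002.03303.

\bibitem[BGKS15]{BGKS} C.~B\"ohning, H.-C.~Graf von Bothmer, L.~Katzarkov, and P.~Sosna, \emph{Determinantal Barlow surfaces and phantom categories}, J. Eur. Math. Soc. \textbf{17} (2015), 1569--1592.

\bibitem[Efi23]{Efimov} A.~I.~Efimov, \emph{Smooth compactifications in derived non-commutative geometry}, European Congress of Mathematics, EMS Press, 2023.

\bibitem[GO13]{GO} S.~Gorchinskiy and D.~Orlov, \emph{Geometric phantom categories}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{117} (2013), 329--349.

\bibitem[HLSZ26]{HLSZ} Z.~He, Y.-Z.~Liu, M.~Sheng, and P.~Zhou, \emph{Phantom subcategories on blow-ups of Hirzebruch surfaces}, arXiv:2609.14694.

\bibitem[Hu18]{Hu} X.~Hu, \emph{Deformation of exceptional collections}, arXiv:1805.04050.

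\bibitem[KKL$^+$25]{Looming} K.~Kemboi, D.~Krashen, T.~Liu, Y.~Liu, E.~Mackall, S.~Makarova, A.~Perry, A.-A.~Robotis, and S.~Venkatesh, \emph{A looming of phantoms}, arXiv:2511.05381.

\bibitem[Kra24]{Krah} J.~Krah, \emph{A phantom on a rational surface}, Invent. Math. \textbf{235} (2024), 1009--1018.

\bibitem[Kuz14]{KuzICM} A.~Kuznetsov, \emph{Semiorthogonal decompositions in algebraic geometry}, Proceedings of the International Congress of Mathematicians (Seoul 2014), Vol.~II, 635--660.

\bibitem[KL15]{KL} A.~Kuznetsov and V.~A.~Lunts, \emph{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015), no.~13, 4536--4625.

\bibitem[LS26]{LS} Y.~Liu and Y.~Shen, \emph{Phantom categories on 3-vertex directed DG quivers}, arXiv:2609.27191.

\bibitem[MXY25]{MXY1} S.~Ma, Y.~Xiong, and S.~Yang, \emph{A new phantom on a rational surface}, arXiv:2511.07114.

\bibitem[MXY26]{MXY2} S.~Ma, Y.~Xiong, and S.~Yang, \emph{Echoes of phantoms on rational surfaces}, arXiv:2608.11796.

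\bibitem[Mil71]{Milnor} J.~Milnor, \emph{Introduction to algebraic $K$-theory}, Annals of Mathematics Studies 72, Princeton University Press, 1971.

\bibitem[Orl16]{Orlov} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. \textbf{302} (2016), 59--105.

\bibitem[vdK77]{vdK} W.~van der Kallen, \emph{Another presentation for Steinberg groups}, Indag. Math. \textbf{39} (1977), 304--312.

\bibitem[Wal65]{Wall} C.~T.~C.~Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. \textbf{81} (1965), 56--69.

\end{thebibliography}

\end{document}
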